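\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\V}{{\mathbb V}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\W}{{\mathsf W}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\bet}{{\boldsymbol\eta}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}

\title{Finiteness and simplicity of all Lyapunov exponents for 2D Navier--Stokes equations with degenerate noise}
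\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Navier--Stokes system on the two-dimensional torus, with arbitrary viscosity and a white noise acting on finitely many Fourier modes; four modes are enough. We prove that all its Lyapunov exponents are finite and pairwise distinct. The process induced on tangent planes of any dimension has a unique stationary measure, and the Furstenberg--Khasminskii formula holds. Finiteness comes from a quantitative bracket condition. Simplicity comes from a finite-dimensional feedback that stabilizes the system to a typical non-stationary solution while changing the asymptotic behaviour of its linearization.
\end{abstract}

\section{Introduction}
Let $\T^2=\R^2/2\pi\Z^2$. We study the randomly forced Navier--Stokes system on~$\T^2$:
\begin{equation}\label{ns}
\p_tu+\langle u\cdot\nabla\rangle u-\nu\Delta u+\nabla P=h+\sum_{i=1}^d g_i\dot\beta_i,\qquad \nabla\cdot u=0 .
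\end{equation}
The velocity $u$ has zero mean, $P$ is the pressure, $\nu>0$, and the $\beta_i$ are independent standard Brownian motions. The fields~$g_i$ are $b_kk^\perp\cos(k\cdot x)$ and $b_kk^\perp\sin(k\cdot x)$, where $b_k\neq0$ and $k$ runs over a finite set $\mathcal K\subset\Z^2\setminus\{0\}$. The force~$h$ belongs to their span. We always assume that
\begin{itemize}
\item[\bf(H)] $\mathcal K$ generates the group $\Z^2$ and contains two vectors of different lengths.
\end{itemize}
An example is $\mathcal K=\{(1,0),(1,1)\}$. Hairer and Mattingly~\cite{HM06,HM08} proved that~\eqref{ns} then has a unique stationary measure~$\mu$, which attracts the law of every solution. The stability of individual solutions is governed by the linearized system
\begin{equation}\label{lns}
\p_tv+\langle u\cdot\nabla\rangle v+\langle v\cdot\nabla\rangle u-\nu\Delta v+\nabla P'=0,\qquad\nabla\cdot v=0,
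\end{equation}
and by its Lyapunov exponents $\lambda_1\ge\lambda_2\ge\dots\ge-\infty$ over the stationary solution, listed with multiplicity. The multiplicative ergodic theorem~\cite{Ru82,LL10} provides these numbers. It does not say whether they are distinct, or even whether any of them is finite.

In finite dimension, simplicity of the Lyapunov spectrum is a classical subject; see~\cite{GR85,GM89} for independent matrices and~\cite{AV07} for cocycles over shifts. For Galerkin truncations of~\eqref{ns}, the projective dynamics and the top exponent were studied in~\cite{BP24}. For the full system, upper bounds have long been available~\cite{CF85}, but the other results are recent. Hairer, Punshon-Smith, Rosati and Yi~\cite{HPRY} proved that $\lambda_1>-\infty$. Lian, Liu and Lu~\cite{LLL} and Punshon-Smith and Rosati~\cite{PR} then proved unique ergodicity of the projective process and the Furstenberg--Khasminskii formula for~$\lambda_1$. These three papers treat the top exponent, for a noise that excites \emph{every} Fourier mode with power-law amplitude. As is pointed out in~\cite{PR}, the estimates behind them were not known for degenerate noise. To our knowledge, neither the finiteness of all the exponents nor the inequality $\lambda_1>\lambda_2$ has been proved for the full system at arbitrary viscosity, for either kind of noise.

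We settle both questions for~\eqref{ns}. Let $H$ be the space of square-integrable divergence-free fields with zero mean, and let $\Gr_p$ be the set of its $p$-dimensional subspaces. System~\eqref{lns} carries $\Gamma_0\in\Gr_p$ to a subspace $\Gamma_t\in\Gr_p$. Put $\Lambda_p=\lambda_1+\dots+\lambda_p$.

\medskip\noindent
{\sc Main Theorem.}
{\it Under hypothesis {\rm(H)}, the following is true for every $\nu>0$ and $p\ge1$.
\begin{itemize}
\item[\bf(a)] All Lyapunov exponents are finite and simple: $\lambda_1>\lambda_2>\lambda_3>\cdots$.
\item[\bf(b)] For every $u(0)\in H$ and all linearly independent $v_1(0),\dots,v_p(0)\in H$, the solutions of~\eqref{lns} almost surely satisfy
$$\lim_{t\to\infty}t^{-1}\log|v_1(t)\wedge\dots\wedge v_p(t)|=\Lambda_p.$$
\item[\bf(c)] The Markov process $(u(t),\Gamma_t)$ has a unique stationary measure $\mu_p$ on $H\times\Gr_p$. If $f_1,\dots,f_p$ denotes an orthonormal basis of~$\Gamma$, then $\sum_j|\nabla f_j|_{L^2}^2$ has finite moments of all orders under~$\mu_p$, and
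\begin{equation}\label{fk}
\Lambda_p=-\int\sum_{j=1}^p\Bigl(\nu|\nabla f_j|_{L^2}^2+(\langle f_j\cdot\nabla\rangle u,f_j)_{L^2}\Bigr)\,\mu_p(du,d\Gamma).
\end{equation}
\end{itemize}}

\noindent
The theorem gives no information on the sign of~$\lambda_1$ or on the size of the gaps. It does not cover the noise of~\cite{HPRY,LLL,PR}, because we use spatial analyticity.

\smallskip
We now describe the proof. By Ledrappier's invariance principle~\cite{Le86}, a multiple exponent produces a measure on a projective space that is determined by the past of the trajectory. The same measure can be recovered from the remote future. For cocycles over hyperbolic systems, one reaches a contradiction by comparing asymptotic orbits~\cite{BGV03,AV10}. Here the flow need not be hyperbolic, and suitable asymptotic orbits have to be constructed.

We obtain them from the idea by which Barbu, Rodrigues and Shirikyan~\cite{BRS} stabilize the Navier--Stokes system to a non-stationary solution. One cancels the low modes of a perturbation at integer times and leaves the high modes to parabolic smoothing. Observability and a truncation show that finitely many controls suffice. In our setting the control is a shift of the Brownian path. A first shift changes the linearized flow in a prescribed direction and hardly moves the solution. The feedback then drives the solution back to the reference trajectory, at a small cost in total variation. The two futures are both typical and converge to each other, while their linearizations differ by an almost arbitrary linear map near the identity. No measure on a projective space is invariant under all such maps.

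The use of this stabilization as a transformation of the noise is due to Shirikyan~\cite{Sh15}. Versions requiring only approximate controllability appear in~\cite{KNS20,LLL}, and Lemma~\ref{L:feedback} below is of the same kind as the construction in~\cite{LLL}.

This argument needs finite exponents. As in~\cite{HPRY}, we show that a tangent plane cannot remain at a high frequency~$N$. Our noise does not act at that frequency, but it reaches it through brackets of length~$O(N)$. A stochastic Taylor expansion of order~$O(N)$ shows that, with high probability, volumes decrease by at most the factor $e^{-CN\log N}$ in time $N^{-1/2}$. Remaining at frequency~$N$ would give the much smaller factor $e^{-\nu N^{3/2}}$. This comparison of a cost with a dissipation rate is in the spirit of~\cite{LR95}.

\smallskip
Section~\ref{S:prelim} fixes the framework. Section~\ref{S:lin} proves that the exponents are finite. Section~\ref{S:stab} constructs the feedback and completes the proof of the Main Theorem. The Appendix contains the invariance principle, a small-ball estimate, and the observability property.

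\subsection*{Notation}
We write $|\cdot|$ for the norms of $H$, of its Hilbert exterior powers $\wedge^pH$, and of operators on them. Spaces are complexified when necessary, and the $L^2$ product $(\cdot,\cdot)$ is extended bilinearly. For an operator~$M$ we set
$\widehat M(v_1\wedge\dots\wedge v_p)=\sum_jv_1\wedge\dots\wedge Mv_j\wedge\dots\wedge v_p$.

The space $E$ consists of the continuous paths $\eta:[0,1]\to\R^d$ with $\eta(0)=0$. It carries the Wiener measure~$\W$, whose Cameron--Martin space is~$\cE$. We fix a countable dense set $\Xi\subset\cE$. Constants $C,c>0$ may change from line to line and may depend on $p$ and on the parameters of~\eqref{ns}.

\section{Preliminaries}\label{S:prelim}
\subsection{Functional spaces and basic estimates}
Let $\Pi$ be the orthogonal projection of $L^2$ onto~$H$. Set
$$L=-\Delta,\qquad B(u,v)=\Pi\langle u\cdot\nabla\rangle v,\qquad \B(u)v=B(u,v)+B(v,u).$$
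The transpose of $\B(u)$ is $\B^*(u)q=-\Pi\bigl((\nabla q+\nabla q^{\rm T})u\bigr)$. Equations~\eqref{ns}, \eqref{lns} become
\begin{gather}
du=X(u)\,dt+\textstyle\sum_ig_i\,d\eta_i,\qquad X(u)=h-\nu Lu-B(u,u),\label{eq.u}\\
v_t+\nu Lv+\B(u)v=0,\label{eq.v}
\end{gather}
with $\eta=\beta$. After subtracting $\sum_ig_i\eta_i$ from~$u$, they make sense for every continuous path~$\eta$.

For $k\in\Z^2\setminus\{0\}$, let $e_k=-{\rm i}k^\perp|k|^{-2}e^{{\rm i}k\cdot x}$, where $k^\perp=(-k_2,k_1)$. This field has vorticity $e^{{\rm i}k\cdot x}$. We write $v=\sum_kv(k)e_k$ and denote by~$\Pi_N$ the projection onto the modes $|k|\le N$. Then
\begin{equation}\label{coef}
\B(e_l)e_k=c(l,k)e_{k+l},\qquad c(l,k)=(l^\perp\cdot k)\bigl(|l|^{-2}-|k|^{-2}\bigr),
\end{equation}
and terms involving the zero mode are taken to be zero. By \cite[Section~4]{HM06}, hypothesis~(H) implies the \emph{saturation property}: every nonzero lattice vector can be reached from $\pm\mathcal K$ by finitely many steps $k\mapsto k+l$ with $l\in\pm\mathcal K$ and $c(l,k)\ne0$.

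We use the following standard facts; see~\cite[Chapter~2]{KS12}. Solutions of~\eqref{eq.u}, \eqref{eq.v} with data in~$H$ are continuous for $t>0$ with values in $H^\infty=H\cap C^\infty$. The map $S:H\times E\to H$ taking $(u(0),\eta)$ to~$u(1)$ is smooth, and $D_uS$ is compact. The energy estimates give
\begin{equation}\label{b0}
|D_uS(u',\eta)|+|D_u^2S(u',\eta)|\le b_0\quad\text{if }|u'-u(0)|\le b_0^{-1},
\end{equation}
where $b_0=b_0(u(0),\eta)=C\exp\bigl(C\int_0^1|\nabla u|^2dt\bigr)$, so that $\log b_0\in L^1(\mu\otimes\W)$. If $u(0)$ is deterministic or has law~$\mu$, then
\begin{equation}\label{mom}
\sup_{t\ge1/4}\E|u(t)|_{H^3}^r<\infty\quad\text{for all }r\ge1 .
\end{equation}

For $\Gamma\in\Gr_p$, let $Q(\Gamma)\in[1,\infty]$ be the supremum of $|\nabla v|^2$ over the unit vectors of~$\Gamma$. The sets $\{Q\le R\}$ are compact for the operator distance between orthogonal projections. For a solution of~\eqref{eq.v}, the quotient $q=|\nabla v|^2/|v|^2$ satisfies $\dot q\le|\B(u)v|^2/(2\nu|v|^2)\le C|u|_{C^1}^2q$; cf.~\cite{BT73}. Hence the linearized flow is injective, and
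\begin{equation}\label{Qgrowth}
Q(\Gamma_t)\le Q(\Gamma_s)\exp\Bigl(C\int_s^t|u|_{C^1}^2\Bigr),\qquad s\le t.
\end{equation}
Moreover, if $w=v_1\wedge\dots\wedge v_p$ and $P_\Gamma$ is the orthogonal projection onto~$\Gamma$, then
\begin{equation}\label{vol}
\frac{d}{dt}\log|w|=-{\rm tr}\bigl((\nu L+\B(u))P_{\Gamma_t}\bigr)\in\bigl[-p\nu Q(\Gamma_t)-C|u|_{C^1},\,-\nu Q(\Gamma_t)+C|u|_{C^1}\bigr].
\end{equation}

We also need the analytic norms $\|u\|_\rho=\sum_ke^{\rho|k|}|u(k)|$ and $|v|_\rho=|e^{\rho\sqrt L}v|$. Note that $c|u|_{C^1}\le\|u\|_0\le C|u|_{H^3}$. The next lemma is a version of the estimate in~\cite{FT89}.

\begin{lemma}\label{L:an}
Let $R\ge1$, $0\le\sigma\le\rho\le1$ and $T\le cR^{-2}$. If $\|u(0)\|_\rho\le R$ and $|\eta|\le1$ on~$[0,T]$, then
$$\|u(t)\|_{\rho+\sqrt t}\le CR,\qquad|v(t)|_{\sigma+\sqrt t}\le C|v(0)|_\sigma,\qquad 0\le t\le T.$$
The same holds for complex initial data, on which the solutions depend holomorphically.
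\end{lemma}

\begin{proof}
We have $\sqrt t\le\sqrt s+\sqrt{t-s}$ and $|k|^je^{\sqrt t|k|-\nu t|k|^2}\le Ct^{-j/2}$ for $j=0,1$. Write $B$ in divergence form and apply Young's inequality to the Fourier coefficients. The bilinear terms in the Duhamel formulas then have norm at most $C\sqrt T$ with respect to $\sup_t\|u(t)\|_{\rho+\sqrt t}$ and $\sup_t|v(t)|_{\sigma+\sqrt t}$. The force contributes a bounded trigonometric polynomial. Thus the Picard iterations converge uniformly when $R\sqrt T$ is small.
\end{proof}

A \emph{polynomial vector field} is a finite sum of continuous multilinear maps of~$H^\infty$ into itself, evaluated on the diagonal. Elements of~$H^\infty$ are regarded as constant fields. We identify fields with first-order differential operators, so that $[Z_1,Z_2]=DZ_2\,Z_1-DZ_1\,Z_2$. In particular,
\begin{equation}\label{br}
[X,e]=\nu Le+\B(e)u,\qquad[e',[X,e]]=\B(e')e\qquad\text{for }e,e'\in H^\infty .
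\end{equation}
The \emph{lift} of~$Z$ to the variables $z=(u,v_1,\dots,v_p)$ is $\widetilde Z(z)=(Z(u),DZ(u)v_1,\dots,DZ(u)v_p)$. Lifting preserves brackets.

\subsection{Setting of the problem}
Let $\eta_k=\beta(k-1+\cdot)-\beta(k-1)\in E$ and $u_k=u(k)$. Thus $u_k=S(u_{k-1},\eta_k)$. Let $\PP$ be the law of the stationary sequence $\omega=(u_k,\eta_k)_{k\in\Z}$, and let $\theta$ be the shift. It is ergodic because $\mu$ is mixing. The past $\omega^-=(u_k,\eta_k)_{k\le0}$ is independent of the future noise $\bet=(\eta_k)_{k\ge1}$, and together they determine~$\omega$. Put
$$A_k=D_uS(u_{k-1},\eta_k),\qquad\cA_k=\wedge^pA_k,\qquad\cA_{n,k}=\cA_n\cdots\cA_{k+1}.$$
The exponents are defined by $\Lambda_p=\lim n^{-1}\E\log|\cA_{n,0}|$, and $\lambda_p\to-\infty$ by compactness.

Suppose that all the exponents are finite, as will be shown in Section~\ref{S:lin}. The multiplicative ergodic theorem~\cite{Ru82,LL10} then gives the following. If $\lambda_j>\lambda_{j+1}$, there is a measurable invariant splitting $H=U_j(\omega)\oplus F_j(\omega)$, where $U_j$ has dimension~$j$ and carries $\lambda_1,\dots,\lambda_j$. The space~$U_j$ depends only on~$\omega^-$, since it consists of the vectors having a backward orbit with growth rate at most~$-\lambda_j$. We set $U_0=\{0\}$ and $\lambda_0=+\infty$.

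Similarly, let $\V(\omega^-)\subset\wedge^pH$ be the finite-dimensional space carrying the top exponent~$\Lambda_p$ of~$(\cA_k)$, and let $\pi_k$ be the invariant projection onto the corresponding space at time~$k$. There is $\gamma\in(0,1/4)$ such that, for almost every~$\omega$, every $\eps>0$, and $0\le k\le n$,
\begin{equation}\label{met}
\begin{gathered}
|\cA_{n,k}|\le Ce^{(\Lambda_p+\eps)(n-k)+\eps k},\qquad
|\cA_{n,k}(I-\pi_k)|\le Ce^{(\Lambda_p-\gamma)(n-k)+\eps k},\\
|(\cA_{k,0}|_{\V})^{-1}\pi_k|\le Ce^{-(\Lambda_p-\eps)k},
\end{gathered}
\end{equation}
with $C=C(\omega,\eps)$. If $\lambda_{p-1}>\lambda_p=\dots=\lambda_{p+m-1}>\lambda_{p+m}$, then
\begin{equation}\label{top}
\V=(\wedge^{p-1}U_{p-1})\wedge U_{p+m-1}\simeq U_{p+m-1}/U_{p-1}.
\end{equation}
If $\lambda_p>\lambda_{p+1}$, then $\pi_0=\wedge^pP_p$, where $P_p$ projects onto~$U_p$ along~$F_p$.

\section{Main estimate for the linearized system}\label{S:lin}
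\subsection{Finiteness of the exponents}

\begin{theorem}\label{T:fin}
Let $(u(0),\Gamma_0)$ be independent of the noise, with $u(0)$ deterministic or of law~$\mu$. Then $\sup_{t\ge1}\E\,Q(\Gamma_t)^r<\infty$ for every $r\ge1$, with a bound independent of~$\Gamma_0$. In particular, $\lambda_p>-\infty$ for all~$p$.
\end{theorem}

Throughout this section, $N$ is a large real number, constants do not depend on it, and
$$\rho=N^{-1/8},\qquad T=N^{-1/2}.$$
The theorem follows from a one-step estimate, proved in the next subsection.

\begin{proposition}\label{P:step}
Let $r\ge1$ and let $N$ be sufficiently large. For all deterministic data with $\|u(0)\|_\rho\le N^{1/8}$ and $Q(\Gamma_0)\le N^2$, we have $\PP\{Q(\Gamma_{2T})>N^{7/4}\}\le N^{-r}$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T:fin}]
Let $s\ge1/2$. Apply Lemma~\ref{L:an} on $[s-\rho^2,s]$, with $R=N^{1/16}$ and initial radius zero. By~\eqref{mom}, the event $\|u(s)\|_\rho>N^{1/8}$ has probability at most $C_rN^{-r}$ for every~$r$. The Markov property and Proposition~\ref{P:step} now give
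\begin{equation}\label{rec}
\PP\{Q(\Gamma_{s+2T})>N^{7/4}\}\le\PP\{Q(\Gamma_s)>N^2\}+C_rN^{-r}.
\end{equation}
Given $t\ge1$, set $N_0=N$, $N_{i+1}=N_i^{8/7}$, $t_0=t$ and $t_{i+1}=t_i-2N_i^{-1/2}$. For large~$N$, all $t_i$ exceed~$1/2$. Iteration of~\eqref{rec} yields
$$\PP\{Q(\Gamma_t)>N^{7/4}\}\le\PP\{Q(\Gamma_{t_i})>N_i^{7/4}\}+C_r\sum_{j<i}N_j^{-r}.$$
The first term on the right tends to zero as $i\to\infty$, because $Q(\Gamma_s)$ is almost surely bounded on $[1/2,t]$. The left side is therefore at most $C_rN^{-r}$, which proves the moment bounds. For the stationary solution, \eqref{vol} then gives $\E\log|\cA_{n,1}|\ge\E\log(|w(n)|/|w(1)|)\ge-C(n-1)$. Hence $\Lambda_p\ge-C$.
\end{proof}

\subsection{Proof of Proposition~\ref{P:step}}
The generator of $z(t)=(u,v_1,\dots,v_p)(t)$ is $Y_0=\widetilde X+\frac12\sum_{i=1}^dY_i^2$, where $Y_i=\widetilde g_i$. For a word $\alpha=(\alpha_1,\dots,\alpha_m)$ in the letters $0,\dots,d$, put $|\alpha|=m$ and
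$$Y_\alpha=Y_{\alpha_1}\cdots Y_{\alpha_m},\qquad I_\alpha(t)=\int_{0<s_1<\dots<s_m<t}d\beta_{\alpha_1}(s_1)\cdots d\beta_{\alpha_m}(s_m).$$
Here $\beta_0(t)=t$, and the integrals are taken in the It\^o sense.

Fix a path $\eta$ with $|\eta|\le1$ on $[0,T]$. Let $J(u)$ be the map $v(0)\mapsto v(T)$ along the solution of~\eqref{eq.u} starting from~$u$, and set
$$\Phi(z)=J(u)v_1\wedge\dots\wedge J(u)v_p.$$
For $0\le a\le1$, let $\cO_a$ be the set of complex~$z$ for which $\|u\|_{a/N}$ and all $|v_j|_{a/N}$ are less than $(2-a)N^{1/5}$. The constants below are independent of~$\eta$.

\begin{lemma}\label{L:word}
{\bf(i)} If $|\alpha|\le N^2$, then $Y_\alpha\Phi$ is holomorphic on $\cO_{1/2}$ and bounded there by $N^{C(|\alpha|+1)}$.

{\bf(ii)} Let $z$ be real, let $v_1,\dots,v_p$ be an orthonormal basis of a subspace~$\Gamma$, and suppose that
\begin{equation}\label{good}
\|u\|_\rho\le N^{1/7},\qquad|v_j|_{1/N}\le N^{1/7},\qquad Q(\Gamma)\le2N^2.
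\end{equation}
Then $|Y_\alpha\Phi(z)|\ge N^{-CN}$ for some word with $|\alpha|\le CN$.
\end{lemma}

\begin{proof}
{\it Step 1: upper bounds.} By Lemma~\ref{L:an}, $\Phi$ is holomorphic on~$\cO_0$ and bounded by~$N^C$. On $\cO_{a+\delta}$, the fields $\widetilde X$ and $\widetilde g_i$ are bounded by $N^C\delta^{-2}$ in the norm defining~$\cO_a$. By the Cauchy inequality, applying one of them to a bounded holomorphic function on~$\cO_a$ gives a holomorphic function on $\cO_{a+\delta}$, and multiplies the bound by at most $N^C\delta^{-3}$. We take $\delta=1/(4|\alpha|)$ and apply this at most $2|\alpha|$ times to obtain~(i).

\smallskip
{\it Step 2: available vector fields.} Say that an operator has \emph{cost at most~$m$} if it equals $\sum_{|\alpha|\le m}c_\alpha Y_\alpha$ with $\sum|c_\alpha|\le N^m$. The cost of a field means that of its lift. Costs add under composition. Forming a linear combination with total coefficient size at most~$N^C$ increases the maximal cost by at most~$C$.

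The field~$X$ has bounded cost. By saturation and~\eqref{br}, so does each $e_k$ with $|k|<3$. Let $|k|\ge3$ and assume, by symmetry, that $k_1\ge k_2\ge0$. Put $l=(1,0)$ if $k_2\ne0$, and $l=(1,1)$ otherwise. Then $|c(l,k-l)|\ge c$ and
$$c(l,k-l)e_k=[e_l,[X,e_{k-l}]].$$
Replacing $k$ by $k-l$ never increases $|k_1|+|k_2|$, and it decreases this sum at least every second time. Hence $e_k$ has cost $O(|k|)$.

Let $z$ be as in~(ii) and put $\bar u=\Pi_Nu$. Consider the fields
$$Z_l=[X,e_l]-\nu Le_l-\B(e_l)\bar u\quad(|l|\le CN),\qquad Z_*=X(\bar u)-X-\sum_{|l|\le N}\bar u(l)Z_l,$$
in which $\bar u$ is a fixed parameter. They have cost $O(N)$ and vanish at~$\bar u$, and
$$DZ_l(\bar u)=\B(e_l),\qquad DZ_*(\bar u)=\nu L.$$
Their lifts are therefore tangent to the affine subspace on which the first component equals~$\bar u$. On it they act on $w=v_1\wedge\dots\wedge v_p$ as $\widehat{\B(e_l)}$ and $\nu\widehat L$.

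Let $\cM$ be a noncommutative polynomial of bounded degree in these operators, with coefficients at most~$N^C$. The polynomial in $\widetilde Z_l,\widetilde Z_*$ obtained by reversing the order of the factors is an operator~$\cD$ of cost $O(N)$, and
\begin{equation}\label{DPhi}
\cD\Phi(\bar u,v_1,\dots,v_p)=(\wedge^pJ(\bar u))\cM w .
\end{equation}
Since the degree is bounded, the argument of Step~1 gives $|\cD\Phi|\le N^C$ on~$\cO_1$, and~\eqref{good} gives $|\cM w|\le N^C$. Also $\|u-\bar u\|_{1/N}\le N^Ce^{-N^{7/8}}$. By the Cauchy inequality, $\cD\Phi(z)$ differs from~\eqref{DPhi} by at most $N^Ce^{-N^{7/8}}$. To prove~(ii), it thus suffices to choose~$\cM$ so that~\eqref{DPhi} has norm at least~$N^{-C}$.

\smallskip
{\it Step 3: transfer to bounded frequencies.} For $\mathbf k=(k^1,\dots,k^p)$, let $w(\mathbf k)=\det(v_j(k^i))$, and extend this coordinate linearly to $\wedge^pH$. The operator $\widehat L$ multiplies it by $|\mathbf k|^2=\sum_i|k^i|^2$. Since $|w|=1$ and $(\widehat Lw,w)\le2pN^2$, we can fix $\mathbf k$ with $|\mathbf k|\le CN$ and $|w(\mathbf k)|\ge N^{-C}$.

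For a tuple $\mathbf n=(n^1,\dots,n^p)$ of lattice vectors, put
$$l^j=n^j-k^j,\qquad\mathbf k_j=(k_j^1,\dots,k_j^p)=(n^1,\dots,n^j,k^{j+1},\dots,k^p).$$
We require that, for all~$j$ and all $i\ne j$,
\begin{equation}\label{generic}
(n^j)^\perp\cdot k^j\ne0,\qquad|l^j|^2-|k^j|^2\ne0,\qquad l^j\cdot(k_j^i-n^j)\ne0 .
\end{equation}
Each left side is a nonzero polynomial in~$\mathbf n$, and their product has degree at most $D=p(2p+1)$. Such a polynomial cannot vanish on the whole grid $\{0,\dots,D\}^{2p}$. We choose~$\mathbf n$ in this grid so that~\eqref{generic} holds, and define
$$\cM_j=\widehat{\B(e_{l^j})}\prod_{i\ne j}(\widehat L-\sigma_{ji}),\qquad\sigma_{ji}=|\mathbf k_j|^2+|l^j|^2-2\,l^j\cdot k_j^i .$$
By~\eqref{coef}, $(\cM_jw')(\mathbf k_j)$ is a sum of $p$ terms. The $i$th term involves the coordinate of~$w'$ obtained by subtracting~$l^j$ from the $i$th entry of~$\mathbf k_j$, and $\widehat L$ acts on that coordinate as~$\sigma_{ji}$. Only $i=j$ survives, so that
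$$(\cM_jw')(\mathbf k_j)=c(l^j,k^j)\Bigl(\prod_{i\ne j}2\,l^j\cdot(k_j^i-n^j)\Bigr)w'(\mathbf k_{j-1}).$$
By~\eqref{generic} and integrality, the coefficient has modulus at least~$N^{-C}$. Hence $\cM=\cM_p\cdots\cM_1$ satisfies $|(\cM w)(\mathbf n)|\ge N^{-C}$.

\smallskip
{\it Step 4: bounded frequencies survive until time~$T$.} Let $\bar u(t)$ be the solution starting from~$\bar u$ with the path~$\eta$. Then $\|\bar u(t)\|_\rho\le CN^{1/7}$ on $[0,T]$. In the range of $\Pi'=\Pi_{N^{1/4}}$, solve the ordinary differential equation
$$\dot q_i=\nu Lq_i+\Pi'\B^*(\bar u(t))q_i,$$
where $q_i(0)$ is the multiple of $e_{-n^i}$ for which $(v,q_i(0))=v(n^i)$. The operator on the right has norm at most $C/T$ with respect to $|\cdot|_\rho$. Thus $|q_i(t)|_\rho\le C$ on $[0,T]$. For every solution of~\eqref{eq.v} along $\bar u(t)$,
$$\Bigl|\frac d{dt}(v,q_i)\Bigr|=\bigl|(v,(I-\Pi')\B^*(\bar u(t))q_i)\bigr|\le N^Ce^{-N^{1/8}}|v(0)|.$$
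Consequently, the pairing of~\eqref{DPhi} with the bounded vector $q_1(T)\wedge\dots\wedge q_p(T)$ equals $(\cM w)(\mathbf n)+O(N^Ce^{-N^{1/8}})$. Together with Step~3, this proves~(ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:step}]
The event $\{\sup_{t\le2T}|\beta(t)|\le1\}$ fails with probability at most $Ce^{-c\sqrt N}$. On it, Lemma~\ref{L:an} and~\eqref{Qgrowth} give
\begin{equation}\label{slow}
\|u(t)\|_\rho\le CN^{1/8},\qquad Q(\Gamma_t)\le2Q(\Gamma_s)\qquad(0\le s\le t\le2T).
\end{equation}
Consider first the time $t_*=N^{-2}$, and suppose that $|\beta|\le1$ up to this time. For $v(0)\in\Gamma_0$ we have $|v(t_*)|\ge c|v(0)|$ by~\eqref{vol} with $p=1$, and $|v(t_*)|_{1/N}\le C|v(0)|$ by Lemma~\ref{L:an}. Hence $u(t_*)$ and any orthonormal basis of~$\Gamma_{t_*}$ form a point~$z$ satisfying~\eqref{good}. We condition on the noise up to~$t_*$ and restart the process $z(t)$ from~$z$.

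Fix a path $\eta$ as above. Lemma~\ref{L:word} provides an integer $m=\lceil CN\rceil$, a real unit vector $y\in\wedge^pH$ and a word with $|\alpha|<m$ such that $\phi=(\Phi,y)$ satisfies $|Y_\alpha\phi(z)|\ge N^{-m}$. Let $n=4m$ and $\tau\le N^{-2}$.

As long as $t\le\tau$ and the restarted Brownian motion stays in the unit ball, $z(t)$ remains in~$\cO_1$. Moreover, $z(t)-\sum_i\widetilde g_i\beta_i(t)$ is $C^1$ in the norm defining~$\cO_{1/2}$. Repeated use of It\^o's formula shows that, on the event that the ball is not left before~$\tau$,
$$\phi(z(t))=\mathcal P(t)+\mathcal R(t),\qquad\mathcal P(t)=\sum_{|\alpha'|<n}Y_{\alpha'}\phi(z)I_{\alpha'}(t).$$
Here $\mathcal R$ is a sum of $(d+1)^n$ iterated integrals of order~$n$, whose integrands $Y_{\alpha'}\phi(z(s))$ are set to zero after the exit time. By Lemma~\ref{L:word}(i) and the It\^o isometry, $(\E\mathcal R(t)^2)^{1/2}\le N^{Cn}\tau^{n/2}$.

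Let $t$ be uniform on $[0,\tau]$ and independent of the noise. Apply Lemma~\ref{L:cw} with $\delta=N^{-r-3}$ to~$\mathcal P$, and Chebyshev's inequality to~$\mathcal R$. Outside an event of probability $O(N^{-r-1})$,
$$|\mathcal P(t)|\ge N^{-C_1n}\tau^{n/4},\qquad|\mathcal R(t)|\le N^{C_1n}\tau^{n/2},$$
where $C_1\ge1$ depends on~$r$ but not on $\tau$, $z$ or~$\eta$. With $\tau=N^{-9C_1}$, this gives $|\Phi(z(t))|\ge N^{-C_rN}$.

Now let $\eta$ be an independent Brownian path on $[0,T]$. By Fubini's theorem, some deterministic $t\le\tau$ satisfies the last inequality with probability $1-O(N^{-r-1})$. By the Markov property, $\Phi(z(t))$ has the same law as $w(t+T)$. Thus, with this probability, the volume decreases by at most the factor $N^{-C_rN}$ on the original time interval $[t_*,t_*+t+T]\subset[0,2T]$. In view of~\eqref{vol} and~\eqref{slow}, we obtain
$$\tfrac12\nu T\,Q(\Gamma_{2T})\le C_rN\log N.$$
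For large~$N$, this implies $Q(\Gamma_{2T})\le N^{7/4}$.
\end{proof}

\section{Stabilization and simplicity of the spectrum}\label{S:stab}
\subsection{Feedback control}
We perturb a trajectory by replacing $u_0$ with~$u_0'$ and $\eta_1$ with $\eta_1+\xi$, where $\xi\in\cE$. The size of the perturbation is $s=|u_0'-u_0|+|\xi|_\cE$. Primes mark the objects that correspond to~$u_0'$ and to a modified noise~$\bet'$.

\begin{theorem}\label{T:stab}
There are Borel maps $\bet\mapsto\bet'$ of $E^\N$, depending on $(u_0,u_0',\xi)$ and satisfying $\eta_1'=\eta_1+\xi$, with the following properties.
\begin{itemize}
\item[\bf(i)] Fix $u_0$ and let $\bet$ have law $\W^\N$. As $s\to0$, the law of~$\bet'$ tends to $\W^\N$ in total variation, and $1_G(\bet')\to1_G(\bet)$ in probability for every Borel set $G\subset E^\N$.
\item[\bf(ii)] For almost every $\omega$, there is $C=C(\omega)$ such that, for all sufficiently small~$s$,
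\begin{equation}\label{decay}
|u_k'-u_k|+|A_{k+1}'-A_{k+1}|\le Ce^{-k}|u_1'-u_1|,\qquad k\ge1.
\end{equation}
\end{itemize}
\end{theorem}

We first construct the control on one time interval.

\begin{lemma}\label{L:feedback}
There are a finite-dimensional subspace $\cE_0\subset\cE$, a bounded Lipschitz map $K:H\times E\to\mathcal L(H,\cE_0)$, and Borel functions $\kappa>0$, $b\ge1$ on $H\times E$ with the following properties. The functions $\log\kappa$ and $\log b$ are $\mu\otimes\W$-integrable, and the mean of $\log\kappa$ is at most~$-3$. If $|u'-u|\le1/b(u,\eta)$ and $\eta'=\eta+K(u,\eta)(u'-u)$, then
$$|S(u',\eta')-S(u,\eta)|\le\kappa(u,\eta)|u'-u|,\qquad|D_uS(u',\eta')-D_uS(u,\eta)|\le b(u,\eta)|u'-u|.$$
\end{lemma}

\begin{proof}
Let $E_*$ be the set in Proposition~\ref{P:obs}. Choose a compact set $\mathcal C\subset H\times E_*$ of measure at least~$1/2$, and let $\eps\in(0,1/2)$.

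Fix $y\in\mathcal C$. By compactness of $D_uS(y)$, there is $N$ with $|(I-\Pi_N)D_uS(y)|<\eps/2$. By Proposition~\ref{P:obs}, each vector of a basis of $\Pi_NH$ can be approximated by elements of $D_\eta S(y)\cE$. Hence there is an operator $K_y:H\to\cE$ of finite rank with $|\Pi_ND_uS(y)+D_\eta S(y)K_y|<\eps/2$. Thus $|D_uS+D_\eta S\,K_y|<\eps$ on a ball centred at~$y$. We take the ball so small that $D^2S$ is bounded on the ball of twice the radius.

Finitely many of these balls, with centres~$y_i$, cover~$\mathcal C$. Take Lipschitz functions $\chi_i\ge0$ supported in them, with $\sum\chi_i\le1$ and with equality on~$\mathcal C$. Put $K=\sum\chi_iK_{y_i}$. The norm of $D_uS+D_\eta S\,K$ is at most~$\eps$ on~$\mathcal C$ and at most $b_0+\eps$ everywhere.

Set $\kappa=2\eps$ on~$\mathcal C$ and $\kappa=b_0+1$ elsewhere, and fix $\eps$ so that the mean of $\log\kappa$ is at most~$-3$. The required inequalities follow from Taylor's formula, with $b$ a large multiple of~$b_0$. We use the bound for $D^2S$ where $K\ne0$, and~\eqref{b0} where $K=0$.
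\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:stab}]
For $k\ge1$, define recursively
$$\eta_{k+1}'=\eta_{k+1}+K(u_k,\eta_{k+1})(u_k'-u_k)\quad\text{if }|u_k'-u_k|\le\sqrt s\,e^{-k},$$
and $\eta_{k+1}'=\eta_{k+1}$ otherwise.

\smallskip
{\it Step 1.} Given $\eta_1,\dots,\eta_k$, the map $\Theta:\eta_{k+1}\mapsto\eta_{k+1}'$ preserves the cosets of~$\cE_0$. On each coset, the conditional law of~$\W$ has a standard Gaussian density~$\varrho$. The supremum and the Lipschitz constant of $\Theta-I$ there are at most $\delta_k=C\sqrt s\,e^{-k}$. For small~$s$, the map $\Theta$ is a bi-Lipschitz bijection of the coset. It therefore changes the conditional law, in total variation, by at most
$$\int|\varrho(\Theta x)\det D\Theta(x)-\varrho(x)|\,dx\le C\delta_k .$$
The shift of~$\eta_1$ changes its law by at most~$Cs$. Since $\eta_1',\dots,\eta_k'$ are functions of $\eta_1,\dots,\eta_k$, we may replace the coordinates one at a time. The law of~$\bet'$ is thus within $C\sqrt s$ of~$\W^\N$. Also $\bet'\to\bet$ in the product topology. Approximating $1_G$ in $L^1(\W^\N)$ by continuous functions with values in $[0,1]$, we obtain~(i).

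\smallskip
{\it Step 2.} By the ergodic theorem, almost surely
$$\prod_{j=1}^{k-1}\kappa(u_j,\eta_{j+1})\le Ce^{-2k},\qquad b(u_k,\eta_{k+1})\le Ce^{k}.$$
Moreover, $|u_1'-u_1|\le Cs$ for small~$s$. By induction, $|u_k'-u_k|$ is at most the above product times $|u_1'-u_1|$. Indeed, for small~$s$ this bound is less than both $\sqrt s\,e^{-k}$ and $1/b(u_k,\eta_{k+1})$ for all~$k$, so Lemma~\ref{L:feedback} applies at the next step. Its second inequality completes the proof of~\eqref{decay}.
\end{proof}

We next compare the linearizations along the two trajectories. The first assertion below is a perturbation result of the type proved in~\cite{Ru82}. The second says that the resulting operator can be steered.

\begin{proposition}\label{P:hol}
For every $p$ and almost every $\omega$, the following holds.
\begin{itemize}
\item[\bf(i)] For small $s$, there is a bounded operator $\cH:\wedge^pH\to\V$ such that
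\begin{equation}\label{hol}
|\cA_{n,0}'-\cA_{n,0}\cH|\le Ce^{(\Lambda_p-\gamma)n},\qquad n\ge0,
\end{equation}
and $\cH\to\pi_0$ as $s\to0$.
\item[\bf(ii)] Let $\Gamma\subset H$ be finite-dimensional, $M\in\mathcal L(H)$ and $\delta>0$. There is $\xi\in\Xi$ such that the operator~$\cH_t$ corresponding to $u_0'=u_0$ and to the shift~$t\xi$ satisfies
$$\bigl|(\cH_t-\pi_0-t\pi_0\widehat M)|_{\wedge^p\Gamma}\bigr|\le\delta t\quad\text{for all small }t>0 .$$
\end{itemize}
\end{proposition}

\begin{proof}
Let $\Delta_k=\cA_k'-\cA_k$. Then $|\Delta_1|\le Cs$. Since $|A_k|$ grows subexponentially, \eqref{decay} gives $|\Delta_k|\le Ce^{-k/2}|u_1'-u_1|$ for $k\ge2$. We use~\eqref{met} with $\eps=1/20$. The identity
$$\cA_{n,0}'=\cA_{n,0}+\sum_{k=1}^n\cA_{n,k}\Delta_k\cA_{k-1,0}'$$
and Gronwall's lemma imply $|\cA_{n,0}'|\le Ce^{(\Lambda_p+\eps)n}$. Define
$$\cH=\pi_0+\sum_{k\ge1}\cH^{(k)},\qquad\cH^{(k)}=(\cA_{k,0}|_\V)^{-1}\pi_k\Delta_k\cA_{k-1,0}'.$$
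We have $|\cH^{(k)}|\le Ce^{2\eps k}|\Delta_k|$, so the series converges and its sum is $O(s)$. Furthermore,
$$\cA_{n,0}'-\cA_{n,0}\cH=\cA_{n,0}(I-\pi_0)+\sum_{k=1}^n\cA_{n,k}(I-\pi_k)\Delta_k\cA_{k-1,0}'-\cA_{n,0}\sum_{k>n}\cH^{(k)} .$$
Each of the three terms is $O(e^{(\Lambda_p-\gamma)n})$, because $\gamma+3\eps<1/2$. This proves~(i).

In the situation of~(ii), let $\p_\xi$ denote differentiation in~$\eta_1$ in the direction~$\xi$. The same estimates give
\begin{equation}\label{first}
\limsup_{t\to0^+}\,\bigl|t^{-1}(\cH_t-\pi_0)-(\cA_1|_\V)^{-1}\pi_1\,\p_\xi\cA_1\bigr|\le C|\p_\xi u_1|,
\end{equation}
where $C$ does not depend on~$\xi$. Apply Proposition~\ref{P:obs} to a basis of~$\Gamma$. We can choose $\xi\in\Xi$ so that $\p_\xi u_1$ is arbitrarily small and $\p_\xi A_1$ is arbitrarily close to $A_1M$ on~$\Gamma$. Then $\p_\xi\cA_1$ is close to $\cA_1\widehat M$ on $\wedge^p\Gamma$. Since $(\cA_1|_\V)^{-1}\pi_1\cA_1=\pi_0$, assertion~(ii) follows from~\eqref{first}.
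\end{proof}

\subsection{Proof of the Main Theorem}
Call a past $\omega^-$ \emph{typical} if the almost sure statements under consideration hold at $(\omega^-,\bet)$ for almost all~$\bet$. Almost every past is typical. Write $\bet^{t\xi}$ for the modified noise with $u_0'=u_0$ and shift~$t\xi$. Theorem~\ref{T:stab}(i) has the following consequence. Given a past and a Borel set~$G$, one can choose for each $\xi\in\Xi$ a sequence $t_i\to0^+$ so that, for almost every~$\bet$,
\begin{equation}\label{same}
1_G(\bet^{t_i\xi})=1_G(\bet)\quad\text{for every }\xi\in\Xi\text{ and all large }i .
\end{equation}
Since $\Xi$ is countable, we are free to let $\xi$ depend on~$\bet$ when using~\eqref{same}.

\medskip\noindent
{\it Step 1: simplicity.} The exponents are finite by Theorem~\ref{T:fin}. Suppose that one of them has multiplicity $m\ge2$, and let $p$ be its first index. By~\eqref{top}, $\dim\V=m$. Every endomorphism of~$\V$ has the form $\widehat M|_\V$, with $M$ vanishing on $U_{p-1}$ and preserving $U_{p+m-1}$.

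Choose orthonormal bases of~$\V$ that depend measurably on the past. In these bases, $\cA_1|_\V$ is an invertible matrix. The positive part of the logarithm of its norm is integrable, and the mean of $\log|\det|$ is $m\Lambda_p>-\infty$. So the logarithm of the norm of its inverse is integrable too.

A Euclidean norm on~$\V$ determines a unique probability measure on the projective space ${\rm P}(\V)$ that is invariant under its isometries. The measures of two norms have relative density proportional to the $m$th power of the ratio of the norms. Let $\varsigma_n(\omega^-,\bet)$ be the measure of the norm $w\mapsto|\cA_{n,0}w|$. By injectivity, it is defined for every~$\bet$. Almost surely,
$$(\cA_1)_*\varsigma_n(\omega)=\varsigma_{n-1}(\theta\omega).$$
Test the averages $n^{-1}(\varsigma_1+\dots+\varsigma_n)$ against a countable dense family of continuous functions, and use weak compactness in $L^2(\PP;\ell^2)$ and Mazur's lemma. This gives deterministic convex combinations $\bar\varsigma_j$ of the averages with $n\ge j$ that converge weakly, almost surely, to a probability measure $\varsigma(\omega)$. Since $(\cA_1)_*\bar\varsigma_j(\omega)$ and $\bar\varsigma_j(\theta\omega)$ differ by at most $2/j$ in total variation, we have $(\cA_1)_*\varsigma(\omega)=\varsigma(\theta\omega)$.

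Apply Theorem~\ref{T:led} to $\theta^{-1}$, the inverse cocycle, and the $\sigma$-algebra of the past. It shows that $\varsigma$ depends only on~$\omega^-$. Fix a typical past. The set
$$G=\{\bet:\bar\varsigma_j(\omega^-,\bet)\to\varsigma(\omega^-)\}$$
then has full measure.

No probability measure on ${\rm P}(\V)$ is invariant under ${\rm SL}(\V)$. Therefore the stabilizer of $\varsigma(\omega^-)$, a closed subgroup of ${\rm GL}(\V)$, has a proper Lie algebra $\mathfrak s\subset{\rm End}(\V)$. Choose $M$ and $\delta>0$ with $\widehat M\V\subset\V$ and ${\rm dist}(\widehat M|_\V,\mathfrak s)>\delta$. Take $\bet\in G$ for which~\eqref{met}, \eqref{same} and Proposition~\ref{P:hol} hold. Let $\xi$ be given by part~(ii) of that proposition, with $\Gamma=U_{p+m-1}$.

For large~$i$, the noise $\bet'=\bet^{t_i\xi}$ belongs to~$G$, and $R_i=\cH_{t_i}|_\V$ is invertible. By~\eqref{hol} and the last inequality in~\eqref{met} with $\eps<\gamma$,
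$$|\cA_{n,0}'w|\big/|\cA_{n,0}R_iw|\to1\quad\text{as }n\to\infty,\text{ uniformly in }w\in\V\setminus\{0\}.$$
Hence $(R_i)_*\varsigma_n(\omega^-,\bet')-\varsigma_n(\omega^-,\bet)\to0$ in total variation. Both noises lie in~$G$, so $R_i$ preserves $\varsigma(\omega^-)$. Every limit point of the bounded sequence $(R_i-I)/t_i$ therefore belongs to~$\mathfrak s$. It also lies within~$\delta$ of $\widehat M|_\V$, a contradiction. This proves~(a).

\medskip\noindent
{\it Step 2: every subspace is transversal to the slow space.} Fix a typical past. We claim that, for every $w=v_1\wedge\dots\wedge v_p\ne0$,
\begin{equation}\label{trans}
\pi_0w\ne0\quad\text{for almost every }\bet .
\end{equation}
Let $G$ be the set of~$\bet$ for which $n^{-1}\log|\cA_{n,0}w|\to\Lambda_p$. By~\eqref{met}, it coincides with $\{\pi_0w\ne0\}$ up to a null set.

We argue by induction on~$p$. Since $P_{p-1}=P_{p-1}P_p$, the claim for $p-1$ shows that $P_pv_1,\dots,P_pv_{p-1}$ are almost surely linearly independent; for $p=1$ there is nothing to check. Choose $M$ so that $Mv_j=0$ for $j<p$ and $Mv_p$ completes these vectors to a basis of~$U_p$. Then $\pi_0\widehat Mw\ne0$. If $\pi_0w=0$, Proposition~\ref{P:hol}(ii) yields $\xi\in\Xi$ with $\cH_tw\ne0$ for all small $t>0$. By~\eqref{hol}, we then have $\bet^{t\xi}\in G$, although $\bet\notin G$. In view of~\eqref{same}, this can happen only on a null set, and~\eqref{trans} follows.

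\medskip\noindent
{\it Step 3: arbitrary initial data.} Let $\psi(u,\Gamma)$ be the probability that the limit in~(b) holds along integer times for the data $(u,\Gamma)$. Suppose that $u_0$ is the endpoint of a typical past, which is true for $\mu$-almost every~$u_0$. Step~2 gives $\psi(u_0,\Gamma)=1$ for all~$\Gamma$.

The function $\psi$ is continuous at each of these points. Indeed, let a sequence $(u_0',\Gamma')$ tend to $(u_0,\Gamma)$, take $\xi=0$, and represent the subspaces by $p$-vectors $w'\to w$. Almost surely $\cH w'\to\pi_0w\ne0$. By~\eqref{hol}, the growth rate for $(u_0',\Gamma')$ and the noise~$\bet'$ is eventually equal to~$\Lambda_p$. Theorem~\ref{T:stab}(i) now implies $\psi(u_0',\Gamma')\to1$.

For arbitrary data, the Markov property gives $\psi(u(0),\Gamma_0)=\E\,\psi(u(n),\Gamma_n)$. The laws of $(u(n),\Gamma_n)$ are tight by~\eqref{mom} and Theorem~\ref{T:fin}. Every weak limit has first marginal~$\mu$, so $\psi$ is continuous and equal to~$1$ almost everywhere with respect to it. Passing to the limit along a subsequence, we get $\psi(u(0),\Gamma_0)=1$.

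Finally, $\int_n^{n+1}|u|_{C^1}dt=o(n)$ almost surely, by~\eqref{mom}. Thus~\eqref{vol} gives
$$\log|w(n+1)|-o(n)\le\log|w(t)|\le\log|w(n)|+o(n),\qquad n\le t\le n+1,$$
and (b) is proved.

\medskip\noindent
{\it Step 4: the stationary measure.} Let $\mu_p$ be the law of $(u_0,U_p(\omega))$. It is stationary for the chain at integer times, because $U_p$ is invariant and depends only on the past.

Let $(u_0,\Gamma_0)$ have any stationary law of this chain. Then $u_0$ has law~$\mu$. Adjoin a past~$\omega^-$, conditionally independent of~$\Gamma_0$ given~$u_0$, and an independent future noise. By~\eqref{trans} and~\eqref{met}, the distance between $\Gamma_n$ and $U_p(\theta^n\omega)$ tends to zero almost surely. Hence the given law equals~$\mu_p$.

The Markov semigroup maps stationary laws of the chain to stationary laws of the chain. By uniqueness, $\mu_p$ is stationary in continuous time. The moment bounds follow from Theorem~\ref{T:fin}. Since $\Lambda_p=\E\log|\cA_1w|$ for a unit vector $w\in\wedge^pU_p$, integration of~\eqref{vol} over $[0,1]$ gives~\eqref{fk}. \qed

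\section{Appendix}
\subsection{Invariance principle}
The following theorem is due to Ledrappier~\cite{Le86}; see also~\cite{AV10}.

\begin{theorem}\label{T:led}
Let $\vartheta$ be an ergodic automorphism of a standard probability space. Let $\mathcal B$ be a sub-$\sigma$-algebra such that $\vartheta^{-1}\mathcal B\subset\mathcal B$ and the $\vartheta^n\mathcal B$ generate all measurable sets, modulo null sets. Let $A$ be a $\mathcal B$-measurable map into ${\rm GL}(m,\R)$ with $\log|A^{\pm1}|$ integrable, and suppose that all Lyapunov exponents of~$A$ coincide. Then every measurable family of probability measures on ${\rm P}(\R^m)$ with $A(\omega)_*\varsigma(\omega)=\varsigma(\vartheta\omega)$ is $\mathcal B$-measurable, modulo null sets.
\end{theorem}

\subsection{Linear combinations of iterated integrals}
We use the Carbery--Wright inequality~\cite[Theorem~8]{CW01}. For a log-concave probability measure on a finite-dimensional space and a polynomial~$f$ of degree at most~$D$ with $\|f\|_{L^2}>0$, the set $\{|f|\le\delta^D\|f\|_{L^2}\}$ has measure at most $CD\delta$. The constant is absolute.

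\begin{lemma}\label{L:cw}
Let $\mathcal P(t)=\sum_{|\alpha|<n}c_\alpha I_\alpha(t)$ with real coefficients. Let $t$ be uniform on $[0,\tau]$, $\tau\le1$, and independent of~$\beta$. For every word with $c_\alpha\ne0$ and every $\delta>0$,
$$\PP\bigl\{|\mathcal P(t)|\le\delta^{2n}\bigl(\tau/(2n^3)\bigr)^{|\alpha|+1}|c_\alpha|\bigr\}\le Cn\delta .$$
\end{lemma}

\begin{proof}
Suppose that the nonzero letters of a word are $\mathbf i=(i_1,\dots,i_r)$, with blocks of $n_0,\dots,n_r$ zeros before, between and after them. Then $I_\alpha(t)$ is the iterated integral of $\prod_jx_j^{n_j}/n_j!$ against $d\beta_{i_1}(s_1)\cdots d\beta_{i_r}(s_r)$. Here $x_j=s_{j+1}-s_j$, $s_0=0$ and $s_{r+1}=t$. Grouping the words with the same~$\mathbf i$, we obtain polynomials $f_{\mathbf i}(x_0,\dots,x_r)$ of degree less than~$n$, whose derivatives at zero are the~$c_\alpha$. By the It\^o isometry,
$$\int_0^\tau\E\mathcal P(t)^2dt=\sum_{\mathbf i}\int_{x_j\ge0,\ \sum x_j\le\tau}f_{\mathbf i}^2\,dx .$$
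Each simplex contains the cube $[0,\tau/n]^{r+1}$. For a polynomial of degree less than~$n$ in one variable, the inequalities of Markov and Nikolskii give
$$|f^{(j)}(0)|\le(2n^3/\tau)^{j+1/2}\|f\|_{L^2(0,\tau/n)}.$$
Applying this in each variable, we obtain $|c_\alpha|\le(2n^3/\tau)^{|\alpha|+1}\|\mathcal P\|_{L^2}$, where the norm refers to the joint law of~$(t,\beta)$.

Write $t=\tau a^2$, so that $a$ has the log-concave density~$2a$ on $[0,1]$. By Brownian scaling, $\mathcal P(t)$ has the law of a polynomial of total degree at most~$2n$ in~$a$ and countably many independent Gaussian variables. Its conditional expectations given~$a$ and finitely many of these variables are ordinary polynomials of degree at most~$2n$, and they converge in~$L^2$. The Carbery--Wright inequality with $D=2n$ passes to the limit and proves the lemma.
\end{proof}

\subsection{Observability of the extended linearized system}
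For $p=1$ and a noise acting on all modes, results of the following type are proved in~\cite{LLL,PR}; see~\cite{BP24} for Galerkin systems. The pathwise use of Brownian irregularity in Step~1 of the proof follows~\cite{MP06,FS13}.

\begin{proposition}\label{P:obs}
There is a Borel set $E_*\subset E$ with $\W(E_*)=1$ such that, for all $\eta\in E_*$, $u\in H$, $p\ge1$ and linearly independent $v_1,\dots,v_p\in H$, the map
$$\cE\ni\xi\mapsto\bigl(\p_\xi S(u,\eta),\ \p_\xi D_uS(u,\eta)v_1,\ \dots,\ \p_\xi D_uS(u,\eta)v_p\bigr)$$
has dense range in $H^{p+1}$.
\end{proposition}

We begin with the algebraic part. Let $\mathfrak M$ be the smallest complex space of operators that contains all $\B(e_l)$ and is stable under commutation with~$L$ and with all $\B(e_l)$. For $M\in\mathfrak M$, write $Me_k=\sum_nM(n,k)e_n$. Only finitely many diagonals of this matrix are nonzero.

\begin{lemma}\label{L:alg}
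Let $R(n,k)$ decay exponentially along each diagonal $n-k={\rm const}$. If $\sum_{n,k}M(n,k)R(n,k)=0$ for all $M\in\mathfrak M$, then $R=0$.
\end{lemma}

\begin{proof}
Repeated commutation with~$L$ shows that $\mathfrak M$ contains the operator $e_k\mapsto f(l\cdot k)c(l,k)e_{k+l}$ for every polynomial~$f$. By the Jacobi identity, it also contains the commutator of any two such operators. Let $l,l'$ be non-parallel and $m=l+l'$. The hypothesis then says that all moments of the complex measure
$$\sum_kR(k+m,k)\Bigl(c(l,k+l')c(l',k)\,\delta_{(l\cdot(k+l'),\,l'\cdot k)}-c(l',k+l)c(l,k)\,\delta_{(l\cdot k,\,l'\cdot(k+l))}\Bigr)$$
on~$\R^2$ vanish. This measure has an exponential moment, so it is zero.

Fix nonzero lattice vectors $n\ne k$. Put $m=n-k$, $l=am+bm^\perp$ and $l'=m-l$. Here $a\in\{2,3\}$ is chosen with $2a\,m\cdot n\ne|n|^2$, and $b$ is a large integer. Then $l'$ is not parallel to~$k$, $l$ is not parallel to~$n$, $|l'|\ne|k|$, and $|l|\ne|n-l|$. Hence $c(l,k+l')c(l',k)\ne0$.

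The atom at $(l\cdot(k+l'),l'\cdot k)$ can be cancelled only by a term of the second kind. Its index would have to be
$$k^*=k+\frac{l\cdot l'}{l\cdot m^\perp}\,m^\perp=k+\Bigl(\frac{a(1-a)}b-b\Bigr)m^\perp .$$
For large~$b$, this is not a lattice point. Thus $R(n,k)=0$ whenever $n\ne k$.

Since $\mathfrak M$ is stable under commutation with $\B(e_l)$, the array
$$R'(n,k)=c(l,n)R(n+l,k)-c(l,k-l)R(n,k-l)$$
satisfies the same hypotheses. Therefore $R'(n,n+l)=0$, that is, $R(n,n)=R(n+l,n+l)$ whenever $c(l,n)\ne0$. Letting such $l$ tend to infinity gives $R(n,n)=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:obs}]
Let $E_*$ consist of the paths such that, for every rational $t\in(0,1)$, each standard basis vector of~$\R^d$ is a limit point of $\tau^{-1/2}(\eta(t+\tau)-\eta(t))$ as $\tau\to0^+$. Scaling and Blumenthal's zero--one law give $\W(E_*)=1$.

Let $u(t)$ and $v_j(t)$ be the solutions with the given data. Take a vector orthogonal to the range, and use it as the data at $t=1$ for the adjoint system
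$$\dot q_0=\nu Lq_0+\B^*(u)q_0+\sum_{j=1}^p\B^*(v_j)q_j,\qquad\dot q_j=\nu Lq_j+\B^*(u)q_j\quad(1\le j\le p).$$
Its solution is smooth in~$x$ for $0<t<1$. By duality, $(q_0(t),g_i)=0$ on $(0,1)$ for all~$i$. For a polynomial field~$Z$ and $\zeta=(u,v_1,\dots,v_p,q_0,\dots,q_p)$, put
$$\chi_Z(\zeta)=(q_0,Z(u))+\sum_{j=1}^p(q_j,DZ(u)v_j).$$
Let $\cI$ be the space of fields for which $\chi_Z(\zeta(t))=0$ on $(0,1)$. It contains the~$g_i$.

\smallskip
{\it Step 1.} We show that $Z\in\cI$ implies $[g_i,Z]\in\cI$ and $[X,Z]\in\cI$. Write $\zeta(t)=y(t)+\sum_i\eta_i(t)G_i$, where $G_i=(g_i,0,\dots,0)$ and $y$ is $C^1$ with smooth values. The derivative of~$\chi_Z$ along~$G_i$ is $\chi_{[g_i,Z]}$. With $\Delta\eta=\eta(t+\tau)-\eta(t)$, Taylor's formula gives
$$\sum_i\chi_{[g_i,Z]}(\zeta(t))\,\Delta\eta_i=O(\tau+|\Delta\eta|^2).$$
Divide by $\sqrt\tau$ and use the definition of~$E_*$. We find that $\chi_{[g_i,Z]}(\zeta(t))=0$ for rational~$t$, and hence for all~$t$.

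By iteration, all derivatives of the polynomial~$\chi_Z$ along the~$G_i$ vanish at~$\zeta(t)$. Thus $\chi_Z(y(t)+\sum_ia_iG_i)=0$ for all $t$ and all $a\in\R^d$. Differentiate in~$t$ and then put $a=\eta(t)$. By the equations for $u$, $v_j$ and~$q_j$, the result is $\chi_{[X,Z]}(\zeta(t))=0$.

\smallskip
{\it Step 2.} By the Jacobi identity, $\cI$ is stable under brackets with the Lie algebra generated by $X$ and the~$g_i$. By~\eqref{br} and saturation, both this algebra and~$\cI$ contain all fields $e_l$ and $\B(e_l)u$. In particular $q_0=0$, so $\cI$ contains every constant field.

Suppose that a linear field $Mu$ belongs to~$\cI$. Then so does $[\B(e_l),M]u$. Moreover,
$$[X,Mu]=Mh+\nu[L,M]u+Z_2(u)\in\cI,$$
where $Z_2$ is homogeneous and quadratic. Taking the bracket with a trigonometric polynomial~$e$, we get $\sum_j(q_j,D^2Z_2(e,v_j))=0$ at every time. By density, we may put $e=u(t)$, which shows that $Z_2\in\cI$. Hence $[L,M]u\in\cI$.

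It follows that $\sum_j(q_j(t),Mv_j(t))=0$ for all $M\in\mathfrak M$ and $0<t<1$. The functions $v_j(t)$ are analytic by Lemma~\ref{L:an}. Lemma~\ref{L:alg} therefore applies, at each such time, to $R(n,k)=\sum_j(q_j,e_n)v_j(k)$. It gives $\sum_j(q_j,e_n)v_j=0$ for all~$n$. The $v_j(t)$ are linearly independent, so all the $q_j(t)$ vanish. Letting $t\to1$, we conclude that the vector orthogonal to the range is zero.
\end{proof}

\end{document}
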